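\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\PP}{{\bf P}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ev}{ev}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The Eisenbud--Harris genus bounds in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Eisenbud--Harris conjecture on curves of high genus in $\PP^n$, $n\geq 8$, for all $\alpha\leq n/2-1$, in the whole conjectured range of degrees and over a field of any characteristic. The curve may be singular or strange. The main step is a version of Castelnuovo's lemma for forms of any degree. Its proof studies products of linear series on a finite set and constructs the required curve one infinitesimal order at a time.
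\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider an integral nondegenerate curve $C\subset\PP^n$ of degree $d$ and arithmetic genus $g$. Castelnuovo's inequality $g\leq\pi_0(d,n)$ is expected to be the first of a sequence. Eisenbud and Harris (\cite{EH}) introduced numbers
$$\pi_\alpha(d,n)=\frac{d^2}{2(n-1+\alpha)}+O(d)$$
and conjectured that for $d\geq 2n+2\alpha-1$ the inequality $g>\pi_\alpha(d,n)$ forces $C$ onto a surface of degree at most $n+\alpha-2$.

In characteristic zero, they proved this for $\alpha=1$, a case going back to Fano (\cite{Fano}), and for all $\alpha$ when $d$ is exponentially large in $n$. After partial results of Ciliberto (\cite{Ci}), Petrakiev (\cite{P}) settled $\alpha=2$ for $n\geq8$, and treated $\alpha=3,4$ for $d\leq 4n+6$ and $d\leq 3n+3$ respectively.

In positive characteristic, Rathmann (\cite{R}) extended the uniform position principle, on which the classical arguments rest, to large classes of curves. The bounds $\pi_0$ and $\pi_1$ are used there in the study of maximal curves over finite fields (\cite{KT}, \cite{T}). We know of no earlier treatment of any $\alpha\geq2$ in positive characteristic that covers the conjectured range of degrees.
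\bigskip

Here we prove the conjecture for $n\geq 8$ and all $\alpha\leq n/2-1$, for every integral curve in every characteristic (Theorem \ref{thm_genus}). We do not reach the range $n/2-1<\alpha\leq n-3$; see Remark \ref{rmk_limit}.
\bigskip

As usual, the problem concerns the Hilbert function of the generic hyperplane section $\Gamma$. In characteristic $p$ there are two cases. If $\Gamma$ is in linearly general position, its monodromy group contains the alternating group. We show that a single small increment $h_\Gamma(l+1)-h_\Gamma(l)$, not too close to the end, then puts $\Gamma$ on a curve of small degree (Theorem \ref{thm_points}). For $l=1$ this is the conjectured generalization of Castelnuovo's lemma. If $\Gamma$ is not in linearly general position, its Hilbert function starts so high that a rough estimate suffices (Theorem \ref{thm_strange}).

The proof of Theorem \ref{thm_points} owes two things to \cite{P}: the systematic use of the symmetry of $\Gamma$, and the idea of looking first for tangent vectors to a base locus. The estimates come from additive combinatorics. We use the intersection argument of Hamidoune's isoperimetric method (\cite{Ham}) and a form of Petridis' proof of Pl\"unnecke's inequality (\cite{Pe}; see \cite{Lec} for vector spaces). The final degree bound follows Lev--Smeliansky (\cite{LS}) and Couvreur--Z\'emor (\cite{CZ}). For a recent treatment of the case of Fano and Eisenbud--Harris in the language of codes, see \cite{CTZ}.

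\subsubsection*{Notation and conventions.}
Fields have arbitrary characteristic. The number of conditions imposed by a projective scheme $X$ on forms of degree $l$ is $h_X(l)$. For subspaces $E,F$ of a commutative algebra, $EF$ is the span of all products. If $E$ is a space of functions on a finite set, $E(-S)$ consists of those vanishing on the subset $S$, and the {\it support} of $E$ is the set of points where some member of $E$ is nonzero.

\section{Projective curves with high genus}

\subsection{The generic hyperplane section}\label{sec_generic}\

\bigskip

Let $C\subset\PP^n$ be as above, over an algebraically closed field. Let $K$ be the function field of the dual projective space, $k$ its algebraic closure, and $G=\operatorname{Aut}(k/K)$. The generic hyperplane $H\cong\PP^{n-1}_k$ meets $C$ transversally in a set $\Gamma$ of $d$ points, which span $H$ and are permuted by $G$. The proof of the standard inequality
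\begin{equation}\label{eq_genus}
g\leq\sum_{l\geq1}\bigl(d-h_\Gamma(l)\bigr)
\end{equation}
(\cite{EH}, Cor.\ 3.2) uses only the restriction sequence and Riemann--Roch, so it holds in every characteristic.

We widen the definition of \cite{P} slightly, to allow the alternating group.

\begin{definition}
Let $K$ be any field, $k$ its algebraic closure and $G=\operatorname{Aut}(k/K)$. A set $\Gamma$ of $d$ points spanning $\PP^{n-1}_k$ is in {\it symmetric position} if $G$ preserves $\Gamma$ and induces a permutation group containing $A_d$.
\end{definition}

Whenever $G$ is transitive on a spanning set $\Gamma$, the coordinate $x_0$ vanishes nowhere on $\Gamma$. We put
$$R=k^\Gamma,\qquad V=\langle 1,x_1/x_0,\dots,x_{n-1}/x_0\rangle\subset R,$$
so that $h_\Gamma(l)=\dim V^l$. The group $G$ acts semilinearly on $R$ and preserves $V$.

We will need the linear form of Kneser's theorem (\cite{MZ}, Thm.\ 3.3).

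\begin{theorem}[Mirandola--Z\'emor]\label{thm_kneser}
Let $\Sigma$ be a finite set and let $E,F\subset k^\Sigma$ have support $\Sigma$. The algebra $\{f: fEF\subset EF\}$ consists of the functions constant on the blocks of a partition of $\Sigma$. If there are $\beta$ blocks, then
$$\dim EF\geq\dim E+\dim F-\beta .$$
\end{theorem}

Since $EF$ is the direct sum of its restrictions to the blocks, we also have $\dim EF\geq\beta$.

We also use a consequence of the classification of finite simple groups (see \cite{Cam}): a $4$-transitive group of degree $d$ that does not contain $A_d$ is one of $M_{11},M_{12},M_{23},M_{24}$. In particular, it has $d\leq24$ and is not $6$-transitive.

\begin{lemma}\label{lemma_mono}
Let $\Gamma$ be the generic hyperplane section of $C$.
\begin{enumerate}
\item[(a)] For $j\leq n$, the group $G$ is transitive on ordered $j$-tuples of linearly independent points of $\Gamma$. In particular, it is $2$-transitive.
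\item[(b)] If $n\geq6$ and $\Gamma$ is in linearly general position, then it is in symmetric position.
\item[(c)] We have $h_\Gamma(l+1)\geq\min\{d,\,h_\Gamma(l)+n-1\}$ for all $l\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The tuples $(p_1,\dots,p_j,H)$, with $p_i\in C\cap H$ independent, form a projective bundle over an open subset of $C^j$. This variety is irreducible, hence so is its generic fibre over the dual space, which is (a). In case (b) the group is therefore $6$-transitive. For (c), apply Theorem \ref{thm_kneser} to $V$ and $V^l$. The partition is preserved by the $2$-transitive group $G$, so $\beta=1$ or $\beta=d$.
\end{proof}

Linearly general position can fail in characteristic $p$. For instance, on the curve $t\mapsto(1:t:t^p:\dots:t^{p^{n-1}})$ the section $\Gamma$ is a coset of a finite additive group.

\subsection{The conjectures of Eisenbud--Harris}\

\bigskip

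For $0\leq\alpha\leq n-2$, put $s=n-1+\alpha$, write $d-1=\lambda s+\epsilon$ with $0\leq\epsilon<s$, and let
$$\mu=\max\Bigl\{0,\Bigl\lfloor\frac{\alpha-n+2+\epsilon}{2}\Bigr\rfloor\Bigr\}.$$
Following \cite{EH}, define
$$
h_\alpha(l)=\begin{cases} ls-\alpha+1,&1\leq l\leq\lambda,\\ d-\mu,& l=\lambda+1,\\ d,& l\geq\lambda+2,\end{cases}
$$
and
$$\pi_\alpha(d,n)=\sum_{l\geq1}\bigl(d-h_\alpha(l)\bigr)=\binom{\lambda}{2}s+\lambda(\epsilon+\alpha)+\mu .$$
The two conjectures below are stated in \cite{P} in characteristic zero. The second is a case of a conjecture of \cite{EGH}.

\begin{conjecture}\label{conj_1}
If $d\geq2n+2\alpha-1$ and $g>\pi_\alpha(d,n)$, then some surface of degree at most $n+\alpha-2$ contains $C$.
\end{conjecture}

\begin{conjecture}\label{conj_2}
Let $1\leq m\leq n-3$. If $\Gamma\subset\PP^{n-1}$ is in symmetric position, $d\geq2n+2m-1$ and $h_\Gamma(2)=2n+m-2$, then some curve of degree at most $n+m-2$ contains $\Gamma$.
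\end{conjecture}

\begin{remark}
Conjecture \ref{conj_1} should be read with $\alpha\leq n-3$. A smooth intersection of four quadrics in $\PP^5$ has $d=16$ and $g=17>15=\pi_3(16,5)$. A surface of degree at most $6$ through it would lie in all four quadrics, by B\'ezout's theorem. This corresponds to the example given in \cite{P} for $m=n-2$.
\end{remark}

\subsection{New results for $\alpha\leq n/2-1$}\

\bigskip

\begin{theorem}\label{thm_genus}
Let $n\geq8$ and $0\leq\alpha\leq n/2-1$. Let $C\subset\PP^n$ be an integral nondegenerate curve of degree $d\geq2n+2\alpha-1$ and arithmetic genus $g$, over an algebraically closed field of any characteristic. If $g>\pi_\alpha(d,n)$, then $C$ lies on an integral surface of degree at most $n+\alpha-2$.
\end{theorem}

For $\alpha=0$ this says that no such curve exists. The theorem rests on two statements about finite sets.

\begin{theorem}\label{thm_points}
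Let $\Gamma\subset\PP^{n-1}$ be a set of $d$ points in symmetric position, over any field. Suppose that for some $l\geq1$ and some $0\leq\gamma\leq n/2-2$,
$$h_\Gamma(l+1)-h_\Gamma(l)=n-1+\gamma,\qquad d\geq h_\Gamma(l+1)+\gamma+2 .$$
Then $\Gamma$ lies on an integral curve of degree at most $n-1+\gamma$.
\end{theorem}

Taking $l=1$ and $\gamma=m-1$ gives Conjecture \ref{conj_2} for $m\leq n/2-1$, in every characteristic.

\begin{theorem}\label{thm_strange}
Let $n\geq8$ and $0\leq\alpha\leq n/2-1$. Suppose that the generic hyperplane section $\Gamma$ of $C$ is not in linearly general position, and lies on no integral curve of degree less than $s=n-1+\alpha$. Then $h_\Gamma(l)\geq\min\{d,\,ls-\alpha+1\}$ for all $l\geq1$.
\end{theorem}

These are proved in Sections \ref{sec_points} and \ref{sec_main}. We first deduce the genus bound.

\begin{proof}[Proof of Theorem \ref{thm_genus}, assuming Theorems \ref{thm_points} and \ref{thm_strange}]
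Write $h=h_\Gamma$.

{\it Step 1. The set $\Gamma$ lies on an integral curve $D$ of degree at most $n+\alpha-2$.}
Suppose not. We show that $h\geq h_\alpha$, which contradicts (\ref{eq_genus}). Note that
\begin{equation}\label{eq_mu}
\epsilon\leq n+\alpha-2,\qquad \frac{\alpha-n+1+\epsilon}{2}\leq\mu\leq\alpha .
\end{equation}
These give $\mu\geq\epsilon-n+1$, that is, $(\lambda+1)s-\alpha+1\geq d-\mu$. So if $\Gamma$ is not in linearly general position, Theorem \ref{thm_strange} gives $h\geq h_\alpha$.

Otherwise $\Gamma$ is in symmetric position. We have $h(1)=n=h_\alpha(1)$. Suppose that $h(l)\geq h_\alpha(l)$ but $h(l+1)<h_\alpha(l+1)$. Put
$$c=d-h(l+1)\geq1,\qquad \gamma=h(l+1)-h(l)-n+1 .$$
By Lemma \ref{lemma_mono}(c), $\gamma\geq0$. Hence $d-h(l)\geq n>\mu$, and $l\leq\lambda$.

If $l<\lambda$, then $\gamma\leq\alpha-1$ and $c>d-h_\alpha(\lambda)=\epsilon+\alpha$, so $c\geq\gamma+2$. If $l=\lambda$, then $c\geq\mu+1$ and $\gamma\leq\epsilon+\alpha-n+1-c$. By (\ref{eq_mu}),
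$$\gamma\leq\frac{\epsilon+\alpha-n-1}{2}\leq\min\{c-2,\ \alpha-1\}.$$
In both cases Theorem \ref{thm_points} gives a curve of degree at most $n+\alpha-2$ through $\Gamma$, a contradiction.

{\it Step 2. Lifting $D$.} We argue as in \cite{P}, by induction on $\alpha$. For $\alpha=0$ the nondegenerate curve $D$ cannot exist. Let $\alpha\geq1$.

If $C$ is not linearly normal, it is an isomorphic projection of a nondegenerate curve $C'\subset\PP^{n+1}$. Replacing $(n,\alpha)$ by $(n+1,\alpha-1)$ leaves $s,\lambda,\epsilon$ unchanged and does not increase $\mu$, so $g>\pi_{\alpha-1}(d,n+1)$. By induction, $C'$ lies on a surface of degree at most $n+\alpha-2$. This degree is less than $d$, so the surface is not the cone over $C$. Its projection is the required surface.

Now let $C$ be linearly normal. As $d>2\deg D$, every quadric through $\Gamma$ contains $D$, and
$$h(2)\leq h_D(2)\leq2\deg D+1\leq3n-5 .$$
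A nondegenerate integral variety of dimension at least $2$ in $\PP^{n-1}$ imposes at least $n+(n-1)+(n-2)$ conditions on quadrics. So $D$ is an irreducible component of the intersection of the quadrics through $\Gamma$. By linear normality, these quadrics lift to quadrics through $C$. Let $B$ be the intersection of all quadrics through $C$. By Bertini's theorem, $H$ cuts each component of $B_{\rm red}$ of dimension at least $2$ in an integral variety of the same degree. Hence $D=S\cap H$ for a surface $S\subset B$ of degree $\deg D$. Since $S$ contains the generic section $\Gamma$, it contains $C$.
\end{proof}

\section{Points in symmetric position with small Hilbert functions}\label{sec_points}

\subsection{Basic setup}\

\bigskip

Until Section \ref{sec_aux}, $\Gamma\subset\PP^{n-1}$ is in symmetric position, and $R,V$ are as in Section \ref{sec_generic}. A subspace of $R$ is {\it invariant} if $G$ preserves it. Orthogonal complements refer to the form $\sum_{p\in\Gamma}f(p)f'(p)$. Products and complements of invariant subspaces are invariant.

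\begin{lemma}\label{lemma_mds}
Let $E\neq0$ be invariant.
\begin{enumerate}
\item[(a)] Any $\dim E$ points of $\Gamma$ impose independent conditions on $E$.
\item[(b)] If $F\neq0$ is any subspace, with support $\Sigma$, then
$$\dim EF\geq\min\{|\Sigma|,\ \dim E+\dim F-1\}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Some set of $\dim E$ points is independent, and $G$ is transitive on sets of that size. This gives (a).

For (b), let $r$ be the minimum and $f=\dim F$. Choose distinct $z_1,\dots,z_r\in\Sigma$, the first $f$ of them independent on $F$. It suffices to find, for each $i$, a product vanishing at $z_1,\dots,z_{i-1}$ but not at $z_i$. This is clear for $i\leq f$. For $i>f$, some member of the basis of $F$ dual to $z_1,\dots,z_f$ is nonzero at $z_i$. It is nonzero at no more than $i-f<\dim E$ of the earlier points. By (a), some element of $E$ vanishes at those points and not at $z_i$.
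\end{proof}

For a nonzero subspace $U\subset R$, put
$$\gamma(U)=\dim VU-\dim U-n+1 .$$

\begin{definition}
A nonzero invariant subspace $U$ is {\it admissible} if
$$\dim U\geq\gamma(U)+2,\qquad\codim VU\geq n,\qquad n\geq2\gamma(U)+4 .$$
\end{definition}

By Lemma \ref{lemma_mds}(b), $\gamma(U)\geq0$ for admissible $U$. Under the hypotheses of Theorem \ref{thm_points}, the space $U=(V^{l+1})^\perp$ satisfies $VU\subset(V^l)^\perp$. So it is admissible, with $\gamma(U)\leq\gamma$. It therefore suffices to prove the following.

\begin{theorem}\label{thm_pair}
If $U$ is admissible, then $\Gamma$ lies on an integral curve of degree at most $n-1+\gamma(U)$.
\end{theorem}

From now on we fix an admissible $U$ with $\gamma(U)$ {\it minimal}, and write
$$\gamma=\gamma(U),\qquad c=\dim U,\qquad M=VU .$$
Admissibility gives
\begin{equation}\label{eq_d}
d\geq c+2n-1+\gamma\geq2n+2\gamma+1 .
\end{equation}

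\subsection{A consequence of minimality}\

\bigskip

For a subspace $\Lambda\subset M^*$, let $\rho(\Lambda)\subset U^*$ be the span of the functionals $u\mapsto\xi(vu)$, where $\xi\in\Lambda$ and $v\in V$.

\begin{lemma}\label{lemma_stable}
If $0<\dim\Lambda\leq\gamma+1$, then $\dim\Lambda\leq2\dim\rho(\Lambda)-1$.
\end{lemma}

\begin{proof}
For $E\subset U$, put $\phi(E)=\dim VE-2\dim E$. Then
$$\phi(E\cap E')+\phi(E+E')\leq\phi(E)+\phi(E').$$
Call $E$ {\it low} if $\phi(E)\leq\phi(U)$. A nonzero low subspace satisfies
\begin{equation}\label{eq_low}
\gamma(E)\leq\gamma-(c-\dim E)\leq\dim E-2 .
\end{equation}
Suppose that the lemma fails for $\Lambda$. The common kernel of $\rho(\Lambda)$ is then a proper low subspace of $U$, of codimension at most $(\gamma+1)/2<c/2$. Enlarge it to a maximal proper low subspace $E_0$.

{\it Step 1. There is a nonzero low subspace of dimension at most $c/3$.}
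If $E$ is low and $E\not\subset E_0$, then $\phi(E+E_0)\geq\phi(U)$ by maximality, so $E\cap E_0$ is low. The same applies to each $G$-conjugate of $E_0$. Hence every intersection of conjugates is low. The intersection of all of them is invariant. It must be zero, since otherwise (\ref{eq_low}) would make it admissible with a smaller value of $\gamma$.

Starting from $U$, intersect with one conjugate at a time until zero is reached, always choosing one that lowers the dimension most. The successive drops are nonincreasing and each is less than $c/2$, so there are at least three. The last nonzero space thus has dimension at most $c/3$.

{\it Step 2. A bound for a double product.}
Let $E$ be a minimal nonzero low subspace of the space just found. Put $e=\dim E$ and $\gamma'=\gamma(E)$. By (\ref{eq_low}), $3\gamma'<\gamma$ and $e\geq\gamma'+2$. By minimality, a nonzero subspace $E'\subset E$ of codimension $\delta\geq1$ satisfies
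\begin{equation}\label{eq_two}
\dim VE/VE'\leq2\delta-1 .
\end{equation}
By Lemma \ref{lemma_mds}(a), the support $\Sigma$ of $E$ has at least $d-c+e$ points. Choose distinct $p_1,\dots,p_{n-1}\in\Sigma$ and a basis $y_0,\dots,y_{n-1}$ of $V$ with $y_i(p_j)=\delta_{ij}$. Multiplication by $y_0$ is injective on $U$, because a nonzero element of $U$ is nonzero at more than $d-c\geq n$ points. For $j\geq1$, let
$$E_j=\{f\in E: y_jf\in\langle y_0,\dots,y_{j-1}\rangle E\},\qquad \delta_j=\dim E/E_j .$$
Then $\sum\delta_j=n-1+\gamma'$. Also $\delta_j\geq1$, since $E_j$ vanishes at $p_j$. Therefore $\delta_j\leq\gamma'+1<e$, and (\ref{eq_two}) applies to $E_j$. As $y_jVE_j\subset\langle y_0,\dots,y_{j-1}\rangle VE$, we obtain
$$\dim V^2E\leq\dim VE+\sum_j(2\delta_j-1)=e+2n-2+3\gamma' .$$

{\it Step 3. Conclusion.}
By (\ref{eq_d}), the last number is less than $|\Sigma|$. Lemma \ref{lemma_mds}(b) now gives $\dim V^2\leq2n-1+3\gamma'$. Put $U'=(V^2)^\perp$. Then $\dim U'\geq\gamma+2$ by (\ref{eq_d}). Moreover $VU'\subset V^\perp$, so $\codim VU'\geq n$ and $\gamma(U')\leq3\gamma'<\gamma$. Thus $U'$ is admissible, contrary to the minimality of $\gamma$.
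\end{proof}

\subsection{The coordinate flags}\

\bigskip

Fix a set $T\subset\Gamma$ of $n-1$ points. Its stabilizer in $G$ induces every permutation of $T$. Let $y_0$ span $V(-T)$; it has no other zero on $\Gamma$. For $p\in T$, choose $y_p\in V$ equal to $1$ at $p$ and to $0$ on the rest of $T$. It is unique modulo $y_0$. By Lemma \ref{lemma_mds}(a), multiplication by $y_0$ is injective on $U$ and on $M$, since both have codimension at least $n$.

For $I\subset T$ and $p\in T\setminus I$, put
$$V_I=\langle y_0,\ y_q: q\in I\rangle=V(-(T\setminus I)),\qquad U_{I,p}=\{u\in U:y_pu\in V_IU\}.$$
The space $U_{I,p}$ lies in $U(-p)$ and grows with $I$. Its codimension in $U$ equals $\dim V_{I\cup p}U/V_IU$. By symmetry this depends only on $j=|I|+1$, and we denote it by $1+\omega_j$. Thus
$$\omega_1\geq\dots\geq\omega_{n-1}\geq0,\qquad\sum\omega_j=\gamma .$$
Let $j_0\leq\gamma$ be the number of nonzero $\omega_j$. Counting dimensions gives
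\begin{gather}
U_{I,p}=U(-p)\quad\text{if }|I|\geq j_0,\label{eq_full}\\
\dim M(-(T\setminus I))/V_IU=\sum_{i>|I|}\omega_i .\label{eq_rest}
\end{gather}

\begin{lemma}\label{lemma_pencil}
For distinct $p,q\in T$, there are $u_0,u_1\in U$ with $y_pu_0=y_0u_1$ and $u_0(q)\neq0$.
\end{lemma}

\begin{proof}
Otherwise $U_{\emptyset,p}$ vanishes at $q$, and by symmetry on all of $T\setminus p$. These points impose $\min\{c,n-2\}\geq\gamma+2$ conditions on $U$. But $U_{\emptyset,p}$ has codimension $1+\omega_1\leq\gamma+1$.
\end{proof}

Let $\Lambda_{I,p}\subset M^*$ be the annihilator of $VU_{I,p}+V_IU$. It contains the evaluation $\ev_p$ and shrinks as $I$ grows. Its dimension depends only on $j=|I|+1$, and we denote it by $b_j$.

\begin{prop}\label{prop_b}
We have $b_1\leq2\omega_1+1$, and $b_j\leq2\omega_j$ for $2\leq j\leq j_0$.
\end{prop}

\begin{proof}
Fix $p$. For each $q\in T\setminus p$, take $u_0$ as in Lemma \ref{lemma_pencil} and form $y_qu_0\in VU_{\emptyset,p}$. Evaluation on $T$ shows that these $n-2$ products are independent modulo $y_0U$. Hence
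\begin{equation}\label{eq_b1}
b_1\leq(n-1+\gamma)-(n-2)=\gamma+1 .
\end{equation}
So Lemma \ref{lemma_stable} applies to every nonzero subspace of $\Lambda_{\emptyset,p}$. Since $\rho(\Lambda_{I,p})$ annihilates $U_{I,p}$, we get $b_j\leq2\omega_j+1$ for all $j$.

Write $L$ for the line spanned by $\ev_p$, in $M^*$ or in $U^*$. Call $\Lambda$ {\it tight} if $L\subset\Lambda\subset\Lambda_{\emptyset,p}$ and $\dim\Lambda=2\dim\rho(\Lambda)-1$. We have $\rho(\Lambda+\Lambda')=\rho(\Lambda)+\rho(\Lambda')$ and $\rho(\Lambda\cap\Lambda')\subset\rho(\Lambda)\cap\rho(\Lambda')$. Add the inequalities of Lemma \ref{lemma_stable} for the sum and the intersection of two tight spaces. It follows that both are tight, and that
\begin{equation}\label{eq_meet}
\rho(\Lambda\cap\Lambda')=\rho(\Lambda)\cap\rho(\Lambda') .
\end{equation}

Suppose that $b_j=2\omega_j+1$ with $2\leq j\leq j_0$. Then $\Lambda_{I,p}$ is tight and different from $L$ for some $I\neq\emptyset$. Let $\Lambda\subset\Lambda_{I,p}$ be minimal among tight spaces different from $L$, and put
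$$J(\Lambda)=\{q\in T\setminus p:\ \xi(y_q\,\cdot)\in L\text{ for all }\xi\in\Lambda\}.$$
This set contains $I$. We claim that it is not all of $T\setminus p$. If it were, the kernel $\Lambda'$ of the map $\Lambda\to\rho(\Lambda)/L$, $\xi\mapsto\xi(y_p\,\cdot)$, would have $\rho(\Lambda')=L$. Lemma \ref{lemma_stable} would give $\Lambda'=L$, so $\dim\Lambda\leq\dim\rho(\Lambda)$. This is impossible for a tight space other than $L$.

A nonempty proper subset of $T\setminus p$ has at least $n-2$ images under permutations. So $\Lambda$ has conjugates $\Lambda_1,\dots,\Lambda_{n-2}\subset\Lambda_{\emptyset,p}$ whose sets $J(\Lambda_i)$ are distinct and of equal size. We show that none of them lies in the sum of the others. This gives $b_1\geq n-1$, contradicting (\ref{eq_b1}).

Suppose that $\Lambda_i$ lies in a sum of others, with as few terms as possible. Write this sum as $\Lambda_h+\Theta$, where $\Theta$ is the sum of $L$ and the remaining terms. Since $\Lambda_i\not\subset\Theta$, some element of $\Lambda_h$ lies in $\Lambda_i+\Theta$ but not in $\Theta$. The minimality of $\Lambda_h$ then gives
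$$\Lambda_h\cap\Theta=L,\qquad\Lambda_h\subset\Lambda_i+\Theta .$$
For $q\in J(\Lambda_i)$ and $\xi\in\Lambda_h$, we conclude that $\xi(y_q\,\cdot)\in\rho(\Theta)\cap\rho(\Lambda_h)$, which is $L$ by (\ref{eq_meet}). So $J(\Lambda_i)\subset J(\Lambda_h)$, a contradiction.
\end{proof}

\begin{cor}\label{cor_sum}
For $0\leq j\leq j_0$, we have
$$\sum_{i\leq j}b_i+\sum_{i>j}\omega_i\leq2\gamma+1\leq n-3 .$$
\end{cor}

\section{Main results}\label{sec_main}

\subsection{The strategy}\

\bigskip

By a {\it relation} we mean an element of the kernel of $V\otimes U\to M$. The relations are bilinear forms, and they define a closed subscheme
$$Z\subset\PP^{n-1}\times\PP^{c-1}.$$
Evaluation embeds $\Gamma$ in $Z$, and $G$ acts semilinearly on $Z$, compatibly with its action on $\Gamma$.

We first show that $Z$ is a smooth curve near each point of $\Gamma$. If its local rings there were Artinian, each of them would be obstructed from growing longer, and Corollary \ref{cor_sum} leaves no room for so many obstructions. We then bound the degree of the curve by Theorem \ref{thm_kneser}.

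Let $\OO_q$ be the local ring of $Z$ at $q\in T$. Trivialize the two hyperplane bundles near $q$, compatibly with evaluation at $q$. This gives maps from $V$, $U$ and $M$ to $\OO_q$ that respect products.

\begin{lemma}\label{lemma_local}
The fibre of $Z\to\PP^{n-1}$ over $q$ is a single reduced point. The maximal ideal of $\OO_q$ is generated by $y_0$.
\end{lemma}

\begin{proof}
By (\ref{eq_full}), $y_qU(-q)\subset V(-q)U$. This proves the first claim, and shows that $V(-q)$ generates the maximal ideal. By Lemma \ref{lemma_pencil}, each $y_p$ with $p\neq q$ equals $y_0u_1/u_0$ in $\OO_q$.
\end{proof}

\subsection{Construction of the curve}\

\bigskip

\begin{prop}\label{prop_curve}
The scheme $Z$ is smooth of dimension one at every point of $\Gamma$.
\end{prop}

\begin{proof}
Suppose not. By Lemma \ref{lemma_local} and symmetry, there is an $N\geq1$ such that $\OO_q\cong k[t]/(t^N)$, with $t=y_0$, for all $q\in T$.

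{\it Step 1. Division by $y_0$.}
For each $q\in T$, define a linear map $\theta_q:V(-q)\to\OO_q$ by $\theta_q(y_0)=1$ and $\theta_q(y_p)=u_1/u_0$, with $u_0,u_1$ chosen as in Lemma \ref{lemma_pencil}. Then $y_0\theta_q(v)=v$. The {\it error at $q$} of a relation $\sum v_i\otimes u_i$ in $V(-q)\otimes U$ is $\sum\theta_q(v_i)u_i$. It is killed by $y_0$, so it lies in the socle of $\OO_q$.

Call $I\subset T\setminus q$ {\it good at $q$} if all relations in $V_I\otimes U$ have error zero at $q$. Equivalently, some linear map $\theta:V_I\to\OO_q$ with $\theta(y_0)=1$ satisfies $\sum\theta(v_i)u_i=0$ for all these relations. Indeed, Lemma \ref{lemma_pencil} forces such a map to agree with $\theta_q$. This second condition involves no choices, so by symmetry goodness depends only on $|I|$. The empty set is good, because $y_0$ is injective on $U$.

Regard $V$, $U$ and $M$ as subspaces of
$$\widetilde R=\prod_{q\in T}\OO_q\times k^{\Gamma\setminus T}.$$
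For $S\subset T$, let $t_S\in\widetilde R$ have components $y_0$ on $S$ and $1$ elsewhere. For $v\in V(-S)$, let $v/t_S$ denote the element with components $\theta_q(v)$ at $q\in S$ and $v$ elsewhere. Thus $t_S\cdot(v/t_S)=v$. For $I\subset T$ and $S=T\setminus I$, put
$$F_I=(V_I/t_S)\,M\subset\widetilde R .$$
Given $p\in S$, write $S'=S\setminus p$ and $\eta=y_p/t_{S'}$. For $v\in V_I$, a check on each component gives $v/t_{S'}=t_p\cdot(v/t_S)$ and $\eta v=y_p\cdot(v/t_{S'})$. Hence
\begin{equation}\label{eq_F}
F_{I\cup p}=t_pF_I+\eta M,\qquad\eta\,V_IU\subset t_pF_I .
\end{equation}

{\it Step 2. If all sets of size at most $j$ are good and $|I|=j$, then}
\begin{equation}\label{eq_upper}
\dim F_I\leq\dim M+b_1+\dots+b_j .
\end{equation}
This is clear for $j=0$. For the inductive step, suppose that $I\cup p$ is good. For $u\in U_{I,p}$, write $y_pu=\sum v_iu_i$ with $v_i\in V_I$. This relation has no error on $S'$, so $\eta u=\sum(v_i/t_{S'})u_i$. Therefore $\eta\,VU_{I,p}\subset t_pF_I$. Together with (\ref{eq_F}), this gives $\dim F_{I\cup p}\leq\dim F_I+\dim\Lambda_{I,p}$.

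{\it Step 3. All sets of size at most $j_0+1$ are good.}
Otherwise, let $j+1\leq j_0+1$ be the least size that is not good. Take $|I|=j$ and $p\in S=T\setminus I$, and put
$$E=t_pF_I+\eta\,M(-S).$$
By (\ref{eq_rest}), (\ref{eq_F}), (\ref{eq_upper}) and Corollary \ref{cor_sum},
\begin{equation}\label{eq_E}
\dim E\leq\dim F_I+\sum_{i>j}\omega_i\leq\dim M+n-3 .
\end{equation}

Let $q\in S'$. There is a relation $y_p\otimes u+\sum v_i\otimes u_i$, with $v_i\in V_I$, whose error at $q$ is nonzero. The relation used to define $\theta_q(y_p)$ has error zero at $q$. Subtracting a multiple of it, we may assume that $u(q)=0$. Then $y_qu\in M(-S)$, so $E$ contains
$$y_q\Bigl(\eta u+\sum(v_i/t_{S'})u_i\Bigr).$$
The components of the bracket are the errors on $S'$, and zero elsewhere. Multiplication by $y_q$ kills all of them except the one at $q$. Thus $E$ contains the socle of $\OO_q$ for each of the $n-2-j$ points $q\in S'$.

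Multiplication by $t_{S'}$ kills these socles, and $t_{S'}E$ contains $t_SF_I=V_IM$. We have $\dim V_IM\geq\dim M+j$, because $y_0M$ has dimension $\dim M$ and vanishes on $I$, while $V_IM$ surjects onto $k^I$. Hence $\dim E\geq\dim M+n-2$, contradicting (\ref{eq_E}).

{\it Step 4. Every relation in $V(-q)\otimes U$ has error zero at $q$.}
Choose $I\subset T\setminus q$ of size $j_0$. Modulo $V_I\otimes U$, the relation has the form $\sum y_p\otimes u_p$, summed over $p\in T\setminus(I\cup q)$. Evaluating at $p$ gives $u_p(p)=0$, so $u_p\in U_{I,p}$ by (\ref{eq_full}). The relation is therefore a sum of relations in the spaces $V_{I\cup p}\otimes U$, and Step 3 applies.

{\it Step 5. A longer arc.}
Choose the trivialization with $y_q=1$ in $\OO_q$. Let $\OO'=k[t]/(t^{N+1})$, so that multiplication by $t$ is a well-defined map $\OO_q\to\OO'$. Lift $V$ to $\OO'$ by $y_q'=1$ and $v'=t\,\theta_q(v)$ for $v\in V(-q)$. For $u\in U(-q)$, use (\ref{eq_full}) to write $y_qu=\sum v_iu_i$ with $v_i\in V(-q)$, and put
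$$u'=t\sum\theta_q(v_i)u_i .$$
By Step 4 this does not depend on the expression chosen. It is linear in $u$ and lifts $u$. Extend it to a linear lift of $U$.

Every relation has the form $y_q\otimes u-\sum v_i\otimes u_i$, with $v_i\in V(-q)$ and $u\in U(-q)$. So the lifts satisfy all relations. They define a homomorphism $\OO_q\to\OO'$ sending $y_0/y_q$ to $t$. It is surjective, which is absurd, as the two rings have lengths $N$ and $N+1$.
\end{proof}

\subsection{The degree of the curve}\

\bigskip

\begin{proof}[Proof of Theorem \ref{thm_pair}, and hence of Theorem \ref{thm_points}]
By Proposition \ref{prop_curve}, each point of $\Gamma$ lies on a unique component of $Z$, which is a curve. Let $X$ be the reduced union of these components, and $D\subset\PP^{n-1}$ its image. By Lemma \ref{lemma_local}, $X\to D$ is an isomorphism over a neighbourhood of $\Gamma$. The components partition $\Gamma$ in a $G$-invariant way. So either $D$ is irreducible, or it has $d$ components, permuted $2$-transitively by $G$.

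Extend the field, let $v$ be a generic member of $V$, and let $\Sigma\subset X$ be its set of zeros. It consists of $\deg D$ points. Since $y_0$ is a local parameter at each point of $T$, some $n-1$ points of $\Sigma$ specialize to $T$ when $v$ specializes to $y_0$. The restrictions of $V$ and $U$ to $\Sigma$ therefore satisfy
$$\dim V_\Sigma\geq n-1,\qquad\dim U_\Sigma\geq\min\{c,n-1\}\geq\gamma+2 .$$
Both have support $\Sigma$. Their product is a quotient of $M/vU$, so it has dimension at most $n-1+\gamma$. The number of blocks in Theorem \ref{thm_kneser} thus satisfies
$$2\leq\beta\leq n-1+\gamma<d .$$

As in Lemma \ref{lemma_mono}(a), the monodromy of $v$ is transitive on the pairs of distinct points of $\Sigma$ that lie on two prescribed components, equal or not. It preserves the partition into blocks. Suppose that $D$ is reducible. Using also the action of $G$, we see that either any two points on different components share a block, or no two do. Then $\beta=1$ or $\beta\geq d$, and both are excluded.

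So $D$ is irreducible and the monodromy is $2$-transitive on $\Sigma$. As $\beta\geq2$, the blocks are single points, and $\deg D=\beta\leq n-1+\gamma$.
\end{proof}

\begin{remark}\label{rmk_limit}
The restriction $\alpha\leq n/2-1$ comes from the factor $2$ in Lemma \ref{lemma_stable}, which produces the bound $2\gamma+1$ in Corollary \ref{cor_sum}. To reach $\alpha\leq n-3$ by this argument one would need $\gamma+1$ there, and we have not been able to obtain it. For the same reason, our results do not include the cases of \cite{P} with $m=3$, $n\leq7$, or with $m=4$ or $\alpha=4$, $n\leq9$.
\end{remark}

\subsection{Sections not in linearly general position}\label{sec_aux}\

\bigskip

It remains to prove Theorem \ref{thm_strange}. We need two auxiliary results.

\begin{lemma}\label{lemma_sg}
Let $\Sigma$ be a finite set spanning $\PP^{r-1}$, such that the line through any two of its points contains a third. Then $h_\Sigma(l)\geq\sum_{i=1}^l\binom ri$ for all $l\geq1$.
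\end{lemma}

\begin{proof}
The cases $r=1$ and $l=1$ are clear. Otherwise, let $\Sigma'$ be the part of $\Sigma$ in a hyperplane spanned by points of $\Sigma$. It satisfies the same hypothesis. Choose $z\in\Sigma\setminus\Sigma'$. Each line joining $z$ to a point of $\Sigma'$ contains another point of $\Sigma\setminus\Sigma'$. Using cones with vertex $z$, and one form that is nonzero at $z$, we get $h_{\Sigma\setminus\Sigma'}(l-1)\geq h_{\Sigma'}(l-1)+1$. Hence
$$h_\Sigma(l)\geq h_{\Sigma'}(l)+h_{\Sigma\setminus\Sigma'}(l-1)\geq h_{\Sigma'}(l)+h_{\Sigma'}(l-1)+1,$$
and the claim follows by induction on $r$.
\end{proof}

Now let $\Gamma$ be the generic hyperplane section of $C$, and put $\Delta(l)=h_\Gamma(l)-h_\Gamma(l-1)$. The next lemma is of the same kind as the maximal growth results of \cite{BGM}. We include a proof valid in every characteristic. It uses this case of Green's restriction theorem (\cite{BH}, Thm.\ 4.2.12): if $B$ is a standard graded algebra over an infinite field and $\dim B_l\leq l$, then $B_l=xB_{l-1}$ for a general $x\in B_1$.

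\begin{lemma}\label{lemma_persist}
If $0<\Delta(l)\leq l$, then either $\Delta(l+1)<\Delta(l)$, or $\Gamma$ lies on an integral curve of degree at most $\Delta(l)$.
\end{lemma}

\begin{proof}
Put $W=V^{l-1}$ and $e=\Delta(l)$. Apply Green's theorem to $\bigoplus V^i/V^{i-1}$. Since $K$ is infinite, we find $x\in V$, fixed by $G$ and separating the points of $\Gamma$, with $V^l=W+xW$. Then $V^{l+1}=V^l+xV^l$, so $\Delta(l+1)\leq e$. Assume equality.

No nonzero element of $W$ is supported at one point, as otherwise transitivity would give $W=R$. So each nonzero member of the pencil $\langle1,x\rangle$ maps $W$ injectively to $V^l$. By Kronecker's normal form, there are $w_1,\dots,w_e\in W$ and $m_1,\dots,m_e\geq0$ such that the elements $x^jw_i$ with $0\leq j\leq m_i+a$ form a basis of $V^{l-1+a}$, for $a=0,1$. Counting dimensions, the same holds for $a=2$.

Let $P=k[X]^e$, with basis $e_i$, and let $P_a$ be the span of the $X^je_i$ with $j\leq m_i+a$. The map $\psi:P\to R$, $X^je_i\mapsto x^jw_i$, is surjective, and it is injective on $P_2$. For $v\in V$, define a $k[X]$-linear endomorphism $A_v$ of $P$ by $A_ve_i\in P_1$ and $\psi(A_ve_i)=vw_i$. Then $\psi A_v=v\psi$.

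If $j<m_i$ and $A_vX^je_i\in P_1$, then $A_vX^{j+1}e_i$ lies in $P_2$ and maps into $V^l$, so it lies in $P_1$. Hence $A_vP_0\subset P_1$, and $A_vP_a\subset P_{a+1}$ for all $a\geq0$. A commutator $[A_v,A_{v'}]$ sends each $e_i$ into $P_2\cap\ker\psi=0$. Also $A_1$ is the identity and $A_x=X$.

So $P$ is a module over the coordinate ring of the affine space $x_0\neq0$. It is free of rank $e$ over $k[x]$, and polynomials of degree at most $a$ applied to $P_0$ span $P_a$, of dimension $\dim W+ae$. The closure $D$ of its support is therefore a curve of degree at most $e$. It contains $\Gamma$, since $\psi$ is surjective. The module $P$ is the quotient of $k[X]\otimes W$ by the elements $X\otimes w-1\otimes xw$ with $w,xw\in W$. So it does not depend on the $w_i$, and $G$ preserves $D$.

The subsets of $\Gamma$ cut by the components of $D$ span a subrepresentation of the permutation representation ${\bf Q}^\Gamma$, of dimension at most $e<d-1$. Since $G$ is $2$-transitive, this subrepresentation consists of constants. So some component of $D$ contains $\Gamma$.
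\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_strange}]
Let $\nu$ be the largest number such that any $\nu$ points of $\Gamma$ are independent. Then $2\leq\nu\leq n-1$. By Lemma \ref{lemma_mono}(a), $G$ is $\nu$-transitive, so the span of any $\nu$ points contains a further point of $\Gamma$. Projection from $\nu-2$ points of $\Gamma$ maps the remaining points injectively onto a set as in Lemma \ref{lemma_sg}. Thus
$$h_\Gamma(l)\geq\sum_{i=1}^l\binom{n-\nu+2}{i}.$$
Some sets of $\nu+1$ points are independent and some are not, so the monodromy group does not contain $A_d$. If $\nu\geq4$, it is a Mathieu group, with $\nu\leq5$ and $d\leq24$. But then $n-\nu+2\geq5$, and the inequality gives $d\geq31$. Hence $\nu\leq3$.

Put $r=n-1\geq7$, so that $s=r+\alpha$ and $\alpha\leq(r-1)/2$. We have shown that
$$h_\Gamma(2)\geq\binom{r+1}{2}\geq2s-\alpha+1,\qquad h_\Gamma(3)\geq\frac{r(r^2+5)}6\geq r^2 .$$
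This proves the theorem for $l\leq2$.

Let $l\geq3$ and $h_\Gamma(l)<d$. By Lemma \ref{lemma_mono}(c), $s-\Delta(i)\leq\alpha$ for $1\leq i\leq l$. By Lemma \ref{lemma_persist}, once $\Delta(i)<s$ for some $i\geq s-1$, the function $\Delta$ decreases strictly until it vanishes. So the positive values of $s-\Delta(i)$ with $s-1\leq i\leq l$ are distinct, and
$$\sum_{i=4}^l\bigl(s-\Delta(i)\bigr)\leq\alpha(s-5)+\frac{\alpha(\alpha+1)}2 .$$
Finally,
$$3s-\alpha+1+\alpha(s-5)+\frac{\alpha(\alpha+1)}2\leq\frac{7r^2+4r+21}{8}\leq r^2\leq h_\Gamma(3).$$
Together these give $h_\Gamma(l)\geq ls-\alpha+1$.
\end{proof}

\end{document}
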